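\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Ps}{\mathcal P}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{On the exact risk and the limit distribution of additive isotonic regression in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least squares estimator (LSE) of a sum of $p$ bounded nondecreasing functions of independent covariates, based on $n$ observations with normal errors. Both $p$ and the functions may vary arbitrarily with $n$. We show that the problem splits asymptotically into $p$ univariate isotonic regressions with a common inflated noise level, which solves a scalar equation involving only univariate risks. This determines the loss of every component with the exact constant, up to a sharp threshold beyond which the mean squared residual tends to zero. The threshold is of order $n/\log n$ for step functions and of order $n^{2/3}$ for smooth increasing functions. Below it, the estimator of a smooth component has Chernoff's limit distribution with the inflated noise level, and this level can be estimated from the data. In particular, the oracle property holds whenever $p=o(n^{2/3})$, and this range cannot be enlarged.
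\end{abstract}

\section{Introduction}

In additive isotonic regression one estimates nondecreasing functions $f_1,\dots,f_p$ on $[0,1]$ from
\begin{equation}\label{model}
Y_i=\mu+\sum_{j=1}^p f_j(X_{ij})+\eps_i,\qquad i=1,\dots,n.
\end{equation}
We take the $X_{ij}$ to be uniform on $[0,1]$ and the $\eps_i$ to be $N(0,\sigma^2)$, all independent. Independent covariates with other continuous distributions reduce to this case by monotone transformations.

Fix $\sigma>0$ and $0<\Gamma_0<\Gamma$. Let $\F$ be the class of nondecreasing functions $g$ with $\int_0^1g=0$ and $V(g):=g(1)-g(0)\le\Gamma$. We assume that $f_j\in\F$ and $V(f_j)\le\Gamma_0$. Apart from this, $p$ and the $f_j$ may depend on $n$ in any way. The LSE $(\hat\mu,\hat f_1,\dots,\hat f_p)$ is any measurable minimizer of
\begin{equation}\label{lse}
\sum_{i=1}^n\Bigl(Y_i-m-\sum_{j=1}^pg_j(X_{ij})\Bigr)^2\qquad\text{over }m\in\R,\ g_1,\dots,g_p\in\F,
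\end{equation}
and $\hat r\in\R^n$ is its vector of residuals. The value of $\Gamma$ appears in none of our limits. Some such bound is needed once $p\gg\sqrt n$. With high probability some observation then has both the largest value of one covariate and the smallest value of another, and the two fitted values there can be moved apart indefinitely without changing the fit.

The univariate problem is well understood. Let $\M\subseteq\R^n$ be the cone of nondecreasing sequences. Given $f$, put $\theta=(f(1/n),\dots,f(1))$, and let $\hat\theta$ be the projection of $\theta+t\zeta$ on $\M$, where $t>0$ and $\zeta\sim N(0,I_n)$. With $|\cdot|$ the Euclidean norm, define
\begin{equation}\label{RD}
R(f;t):=\E|\hat\theta-\theta|^2,\qquad D(f;t):=\frac1t\,\E\ip{\zeta}{\hat\theta-\theta}.
\end{equation}
By Meyer and Woodroofe \cite{MW}, $D(f;t)$ is the expected number of distinct values of $\hat\theta$. The bounds of Zhang \cite{Zhang}, Chatterjee, Guntuboyina and Sen \cite{CGS} and Bellec \cite{Bellec} show that $R(f;t)$ adapts to $f$: its order ranges from $\log n$ for step functions to $n^{1/3}$ for strictly increasing functions.

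We ask how much of this survives when many functions are fitted at once, with no penalty and no variable selection. We answer the question (1) for the global loss and (2) at a point.

\subsection{The exact risk and a phase transition}

Consider the equations
\begin{equation}\label{fp}
\tau^2=\sigma^2+\frac1n\sum_{j=1}^pR(f_j;\tau),\qquad \gamma=\frac1n\sum_{j=1}^pD(f_j;\tau).
\end{equation}
The first has at most one solution $\tau>0$, and we put $\gamma=\infty$ if it has none. Theorem~\ref{main} shows that, as long as $\gamma$ stays away from one from below,
\[
n\int_0^1(\hat f_j-f_j)^2=(1+o_P(1))\,R(f_j;\tau)\qquad\text{for each }j.
\]
Every component therefore keeps its univariate adaptation, and the whole effect of the other components is to replace $\sigma$ by $\tau$. When $\gamma\ge1$, we have $|\hat r|^2/n\to0$, so the LSE asymptotically interpolates the noise.

If all the $f_j$ vanish, the transition is at $p\sim n/\log n$, and $\tau$ diverges as it is approached. If they are all smooth and strictly increasing, it is at an explicit multiple of $n^{2/3}$, and $\tau^2$ increases only to $2\sigma^2$.

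\subsection{The limit distribution at a point}

Let $\mathbb Z$ have Chernoff's distribution, that of the minimizer of $\mathbb B(x)+x^2$ for a two-sided Brownian motion $\mathbb B$. Theorem~\ref{point} shows that, throughout the range $\limsup\gamma<1$,
\begin{equation}\label{chern}
\Bigl(\frac{n}{4\tau^2f_1'(x_0)}\Bigr)^{1/3}\bigl(\hat f_1(x_0)-f_1(x_0)\bigr)\to_d\mathbb Z
\end{equation}
at each interior point near which $f_1$ has a continuous positive derivative. No smoothness or sparsity is required of the other components. When $\tau\to\sigma$, this is the limit that one would obtain if $f_2,\dots,f_p$ were known, which is called the oracle property. To our knowledge, neither exact risk asymptotics nor a limit distribution was previously available for this estimator with growing $p$.

Our proofs use the independence of the covariates and the normality of the errors. We make no claim without these assumptions, nor about the individual components when $\gamma\ge1$.

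\subsection{Organization of the paper}

Section~\ref{sec:main} contains the risk theorem and examples. Section~\ref{sec:uni} collects the univariate facts that we need. In Section~\ref{sec:add} we analyze the effect of adding one covariate and prove the risk theorem. The limit \eqref{chern} is proved in Section~\ref{sec:point}.

\section{The exact risk of the additive LSE}\label{sec:main}

Put $b=\tau(1-\gamma)$ if $\gamma<1$, and $b=0$ otherwise. Let $\widehat{\mathrm{df}}$ be the divergence of the fitted vector $Y-\hat r$ with respect to $Y$.

\begin{theorem}\label{main}
For every sequence of models \eqref{model}, we have $|\hat r|/\sqrt n-b\to0$ in probability. If $\limsup\gamma<1$, then $\tau$ is bounded and the following hold in probability, the second for every sequence $j=j_n$:
\begin{gather}
\sum_{j=1}^p\int_0^1(\hat f_j-f_j)^2-(\tau^2-\sigma^2)\to0,\qquad
\frac{n\int_0^1(\hat f_j-f_j)^2}{R(f_j;\tau)}\to1,\label{m1}\\
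\frac{\widehat{\mathrm{df}}}n-\gamma\to0,\qquad
\hat\tau-\tau\to0,\quad\text{where }\hat\tau:=\frac{|\hat r|/\sqrt n}{1-\widehat{\mathrm{df}}/n}.\label{m2}
\end{gather}
\end{theorem}

Both the examples and the proof use a variational form of \eqref{fp}. Define
\begin{equation}\label{phi}
\varphi(f;t):=\E\max_{v\in\M-\theta}\Bigl(\ip\zeta v-\frac{|v|^2}{2t}\Bigr)=tD(f;t)-\frac{R(f;t)}{2t}.
\end{equation}
The maximizer is $\hat\theta-\theta$. Since $|v|^2/t$ is jointly convex, $\varphi$ is concave in $t$, with $\varphi(0+)=0$ and $\varphi'=R/(2t^2)$. Hence $R/t^2$ is nonincreasing, and
\[
\psi:=\varphi-t\varphi'=tD-R/t
\]
is nonnegative and nondecreasing. Also $\varphi$ is convex in $1/t$, so $R$ is nondecreasing. We write $R_j,\varphi_j,\psi_j$ when $f=f_j$, and set
\[
\Psi_k(t):=\frac{\sigma^2}{2t}+\frac t2-\frac1n\sum_{j\le k}\varphi_j(t).
\]
This function is strictly convex, and
\begin{equation}\label{leg}
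\Psi_k(t)-t\Psi_k'(t)=\frac{\sigma^2}t-\frac1n\sum_{j\le k}\psi_j(t)\le\frac{\sigma^2}t.
\end{equation}
If $b_k:=\inf\Psi_k$ is positive, then \eqref{leg} and $\Psi_k'(\sigma)\le0$ show that the infimum is attained at a point $t_k\in[\sigma,\sigma^2/b_k]$. The first equation in \eqref{fp} says that $\Psi_p'(\tau)=0$, and then $\Psi_p(\tau)=\tau(1-\gamma)$. Thus $b=(b_p)_+$.

\begin{remark}[The oracle property]
By Lemma~\ref{oracle}, $R(f_j;t)$ and $D(f_j;t)$ have the same order, which is at most $n^{1/3}$. If $\sum_jR(f_j;\sigma)=o(n)$, it follows that $\gamma\to0$ and $\tau\to\sigma$. This holds whenever $p=o(n^{2/3})$. It still holds if $o(n/\log n)$ irrelevant covariates are added to the model. Conversely, $\tau\to\sigma$ implies $\sum_jR(f_j;\sigma)=o(n)$.
\end{remark}

\begin{remark}[Connection to Gaussian designs]
Equations of the form \eqref{fp} are known for linear models with a Gaussian design matrix and a convex constraint; see Thrampoulidis, Oymak and Hassibi \cite{TOH} and especially Han \cite{Han}. Those results rest on Gaussian comparison inequalities. The design matrix in \eqref{model} is a row of $p$ independent permutation matrices, with one nonzero entry in each column, and those inequalities do not apply to it. We instead leave out one covariate at a time, an idea used for parametric models by El Karoui et al.\ \cite{EK} and Sur and Cand\`es \cite{SC}. Here the omitted parameter is a function, whose effective dimension diverges.
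\end{remark}

In the examples, the $f_j$ are taken from a fixed finite family.

\begin{example}[Step functions]\label{ex1}
If $f$ is constant on each of $k$ intervals of positive length, with jumps between them, then $\varphi(f;t)=\frac12tk\log n+O(1)$. For the upper bound, drop the constraints between the pieces and use that the monotone cone in $\R^m$ has statistical dimension $\sum_{i\le m}1/i$ \cite{ALMT}. For the lower bound, truncate the error of each separate fit at half the smallest jump. This costs $O(1)$, as in the proof of Lemma~\ref{oracle}(ii).

Suppose that $f_j$ has $k_j$ pieces and $n^{-1}\log n\sum_jk_j\to\kappa$. The transition is then at $\kappa=1$, and $\tau^2\to\sigma^2/(1-\kappa)$ for $\kappa<1$. These are the formulas for ordinary least squares with $\log n$ parameters per piece.
\end{example}

\begin{example}[Smooth functions]
Let $f$ have a continuous positive derivative on $[0,1]$. The univariate limit theorem \cite{Brunk,Wright}, together with the fourth moment version of \eqref{ptw} below, gives
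\[
R(f;t)\sim c_*n^{1/3}t^{4/3}\int_0^1(f')^{2/3},\qquad c_*=4^{2/3}\,\E\mathbb Z^2\approx0.664.
\]
We integrate $\varphi'=R/(2t^2)$, using the bound $R\le C(n^{1/3}t^{4/3}+t^2\log n)$ of \cite{Zhang} near $t=0$, and obtain $\varphi\sim3R/(2t)$.

Suppose that $c_*n^{-2/3}\sum_j\int(f_j')^{2/3}\to\Lambda$, the sum being over the smooth components, and that the remaining components are as in Example~\ref{ex1}. Then
\[
\Psi_p(t)\to\frac{\sigma^2}{2t}+\frac{(1-\kappa)t}2-\frac32\Lambda t^{1/3}.
\]
The infimum of the limit is positive exactly when
\[
\kappa+2\Lambda^{3/2}/\sigma<1,
\]
and in that case the limit of $\tau$ solves $(1-\kappa)\tau^2=\sigma^2+\Lambda\tau^{4/3}$. At the boundary of this region, $\tau^2=2\sigma^2/(1-\kappa)$. For instance, if $\sigma=1$ and $f_j(x)=x-\frac12$ for all $j$, the transition is at $p\approx0.95\,n^{2/3}$. For every smaller positive multiple of $n^{2/3}$, the limit of $\tau$ exceeds $\sigma$ and the oracle property fails.
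\end{example}

\section{The quantity $R(f;t)$}\label{sec:uni}

In this section we fix $f\in\F$ with $V(f)\le\Gamma_0$ and put $T=\F-f$. Members of $T$ have mean zero and are bounded by $2\Gamma$. Let $X=(X_1,\dots,X_n)$ be a uniform sample, and write
\[
\|u\|^2=n\int_0^1u^2,\qquad u(X)=(u(X_1),\dots,u(X_n)).
\]
From now on $n$ is large and $t$ ranges over a fixed compact subset of $(0,\infty)$. Constants $c,C$ may depend on this set and on $\sigma,\Gamma_0,\Gamma$. All estimates are uniform in $f$.

For an interval $I$, let $|I|$ be its length and $kI$ the concentric closed interval of length $k|I|$. Call a dyadic interval $I$ \emph{regular} if $5I\subseteq[0,1]$ and $n|I|(\osc_{5I}f)^2\le1$. Let $\Ps$ be the partition of $[0,1]$ into the maximal dyadic intervals that are regular or have length at most $1/n$, and let $N=N(f)$ be their number. Each of them has $n|I|>1/2$. For $u\in T$, put $\omega_I(u)=\osc_I(f+u)+\osc_If$.

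\begin{lemma}\label{part}
We have $\log_2n\le N\le Cn^{1/3}$. For $L\ge1$, at most $C\sqrt L$ members of $\Ps$ have $n|I|\le L$. Moreover,
\begin{equation}\label{struct}
\sum_{I\in\Ps}n|I|\,\omega_I(u)^2\le C(\|u\|^2+N)\qquad\text{for all }u\in T.
\end{equation}
\end{lemma}

\begin{proof}
The intervals $[0,2^{-k})$ are not regular, so $N\ge\log_2n$. At most $4+5\Gamma\sqrt{n\ell}$ dyadic intervals of length $\ell$ are not regular, and each member of $\Ps$ is half of such an interval with $\ell>1/n$. Summing over $\ell$ gives the bound $C\sqrt L$. The choice $L=n^{2/3}$ then gives $N\le Cn^{1/3}$.

If $I$ is regular, then $\osc_I(f+u)$ is at most the difference between the averages of $f+u$ over the two adjacent intervals of length $|I|$. Therefore $n|I|\omega_I(u)^2\le C(1+\|u\one_{3I}\|^2)$. Any other member of $\Ps$ contributes at most $4\Gamma^2$.

It remains to see that the intervals $3I$, for regular $I\in\Ps$, have bounded overlap. Every dyadic subinterval of $3I$ of length $|I|/2$ is regular, so any $I'\in\Ps$ overlapping $3I$ has $|I'|\ge|I|/2$. If $|I'|>|I|$, then $I'$ is regular and $I\subseteq3I'$, and the same argument gives $|I'|\le2|I|$. Hence almost every point lies in at most nine of the intervals $3I$.
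\end{proof}

Let $E$ be the union of the members of $\Ps$ with $n|I|\le N^{3/2}$. By the lemma, $E$ consists of $O(N^{3/4})$ intervals, its length is $O(n^{-1/4})$, and
\begin{equation}\label{small}
\sup_{E^c}|u|\le C(\|u\|+\sqrt N)\,N^{-3/4}\qquad\text{for all }u\in T.
\end{equation}
We use two seminorms. Split each member of $\Ps$ into $K$ equal intervals $J$, and put $[v]_K^2=\sum_Jn|J|\sup_Jv^2$. For a signed measure $Z$, or any additive function of intervals, put
\[
\|Z\|_*^2=\sum_{I\in\Ps}\frac1{n|I|}\sup\{Z(J)^2: J\subseteq I\text{ an interval}\}.
\]
For $z\in\R^n$, let $Z_z=\sum_iz_i(\delta_{X_i}-\mathrm{Leb})$. Then $\ip z{u(X)}=\int u\,dZ_z$ for $u\in T$.

\begin{lemma}\label{nets}
\textup{(i)} If $\sup|v|\le4\Gamma$, then $|v(X)|^2\le2[v]_K^2+\Xi_K$, where $\Xi_K$ does not depend on $v$ and $\E\Xi_K^2\le C_K$.

\textup{(ii)} Let $F$ be a union of $N_F$ members of $\Ps$, let $\rho\ge\sqrt N$, and consider the functions $u\one_F$ with $u\in T$ and $\|u\|\le\rho$. They satisfy $[u\one_F]_K\le\|u\one_F\|+C\rho/\sqrt K$. For each $\alpha>0$ there is $K=K(\alpha)$ such that they contain an $\alpha\rho$-net for $[\cdot]_K$ with at most $\exp(C_\alpha N_F)$ elements.

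\textup{(iii)} For $u\in T$ and a signed measure $Z$, we have $|\int u\,dZ|\le C(\|u\|+\sqrt N)\|Z\|_*$.

\textup{(iv)} For fixed $z$, we have $\E\|Z_z\|_*^2\le CN|z|^2/n$ and $\E\|Z_z\|_*^4\le CN^2\sum_iz_i^4/n$.
\end{lemma}

\begin{proof}
(i) Take $\Xi_K=16\Gamma^2\sum_J(n_J-2n|J|)_+$, where $n_J$ counts the sample points in $J$. Its $L^2$ norm is at most $C\sum_Je^{-cn|J|}$, which is at most $C_K$ by Lemma~\ref{part}.

(ii) Let $\Pi u$ be obtained by averaging $u$ over each $J$. Since $\sum_{J\subseteq I}\omega_J\le\omega_I$, inequality \eqref{struct} gives $[u-\Pi u]_K^2\le C\rho^2/K$. The functions $(\Pi u)\one_F$ lie in a ball of radius $\rho$ in a space of dimension $KN_F$ on which $[\cdot]_K=\|\cdot\|$. Both claims follow.

(iii) Write $f+u$ and $f$ on $I$ as integrals of the indicators of their level sets, which are intervals. With $u_I$ the average of $u$ over $I$, this gives
\[
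\Bigl|\int_Iu\,dZ\Bigr|\le(|u_I|+2\omega_I(u))\sup_{J\subseteq I}|Z(J)|.
\]
Now use the Cauchy--Schwarz inequality and \eqref{struct}.

(iv) By symmetrization and the inequalities of Doob and Khintchine,
\[
\E\sup_{J\subseteq I}Z_z(J)^{2k}\le C\,\E\Bigl(\sum_iz_i^2\one\{X_i\in I\}\Bigr)^k,\qquad k=1,2.
\]
For $k=1$ the right side is $C|z|^2|I|$. For $k=2$ it is at most $C(n|I|)^2\sum_iz_i^4/n$. Sum over $I$, using Minkowski's inequality when $k=2$.
\end{proof}

We next view the estimator in \eqref{RD} as a function. For $y\in\R^n$, let $\bar y$ be the step function equal to $y_k$ on $((k-1)/n,k/n]$. Let $Z'$ be the measure with density $n(\bar\theta+t\bar\zeta-f)$, and put
\[
U=\bar{\hat\theta}-f,\qquad Q(u)=\tfrac12\|u\|^2-\int u\,dZ'.
\]

\begin{lemma}\label{oracle}
\textup{(i)} We have $cN\le R\le t^2D\le CN$. The functions $R,\varphi,\psi$ of $t$ are bounded by $CN$ and are $CN$-Lipschitz.

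\textup{(ii)} For all $u\in T$, we have $Q(u)\ge Q(U)+\frac12\|u-U\|^2$. Equality holds for some $\tilde U\in T$ with $\E\|\tilde U-U\|^2\le C$.

\textup{(iii)} We have $\|U\|^2=R+o_P(N)$, $Q(U)=-t\varphi+o_P(N)$ and $\|U\one_E\|^2=o_P(N)$. Also $\sup_J|\int_JU|=O_P(n^{-1/2})$, the supremum being over intervals.
\end{lemma}

\begin{proof}
We begin with (ii). Up to a constant, $Q(u)$ equals $\frac12\|f+u-\bar\theta-t\bar\zeta\|^2$. The projection of this step function on the nondecreasing functions is $f+U$, which proves the inequality. Put $c_0=(\Gamma-\Gamma_0)/2$, and obtain $f+\tilde U$ by truncating $\hat\theta$ to $[\theta_1-c_0,\theta_n+c_0]$ and subtracting the mean. The change is constant on the level sets of $\hat\theta$. It is therefore orthogonal to the residuals, and equality holds.

The min--max formula bounds $\hat\theta_k-\theta_n$ by the largest average of $t\zeta$ over the sets $\{l,\dots,n\}$ with $l\le k$. Doob's inequality gives $\E(\hat\theta_k-\theta_n)_+^4\le C(n-k+1)^{-2}$, and the lower end is symmetric. Truncation thus moves $\hat\theta$ by $O(1)$ in mean square. So does centering, since $\hat\theta$ has the same mean as $\theta+t\zeta$.

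For (i), we use a pointwise inequality from the proof of Theorem~3.1 of \cite{CGS}:
\begin{equation}\label{ptw}
\E(\hat\theta_k-\theta_k)_+^2\le2(\theta_{k+m}-\theta_k)^2+\frac{8t^2}{m+1},\qquad0\le m\le n-k,
\end{equation}
together with its mirror image for the negative part. For $k/n\in I\in\Ps$, take $m=\lfloor n|I|\rfloor$ if $I$ is regular and $m=0$ otherwise. This gives $\E(\hat\theta_k-\theta_k)^2\le C/(n|I|)$. Since $\|\bar\theta-f\|\le\Gamma$, we obtain $R\le CN$ and $\E\|U\one_E\|^2\le CN^{3/4}$.

With $v=\hat\theta-\theta$, direct expansion shows that $Q(U)$ differs from $\frac12|v|^2-t\ip\zeta v$ by a term that is bounded in $L^2$. Also $\E\|Z'\|_*^2\le CN$ by Doob's inequality. Hence $t\varphi\le C+\E\int\tilde U\,dZ'\le CN$, by Lemma~\ref{nets}(iii). The other upper bounds, the inequality $R\le t^2D$ and the Lipschitz bounds follow from the properties listed after \eqref{phi}.

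For the lower bound, let $I\in\Ps$ have $m:=n|I|\ge2$, which excludes $O(1)$ intervals. Let $k/n\in I$ and $e=(32m)^{-1/2}$. The interval $I$ is regular and its dyadic parent is not. After a reflection if necessary, we therefore have $\theta_i\ge\theta_k+2e$ for all $i$ with $k+7m\le i\le n$, a condition that may be vacuous. Put $k'=k-\lfloor m\rfloor$. For every $l\ge k$,
\[
\sum_{i=k'}^l(\theta_i+t\zeta_i-\theta_k-e)\ge t\sum_{i=k'}^k\zeta_i-C\sqrt m+\sum_{i=k+1}^l(t\zeta_i+e).
\]
With probability at least $1/2$, the last sum exceeds $-t^2/e$ for all $l$. The first sum on the right is independent of it and has variance of order $m$. With probability at least $c$, the left side is thus nonnegative for all $l$, and then $\hat\theta_k\ge\theta_k+e$ by the min--max formula. Summing over $k$ gives $R\ge cN$.

Finally, $|v|$ and $(2t\ip\zeta v-|v|^2)^{1/2}$ are $t$-Lipschitz functions of $\zeta$. Gaussian concentration gives the first two claims of (iii). The last is Marshall's inequality, which bounds the partial sums of $v$ by the largest absolute partial sum of $t\zeta$.
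\end{proof}

The next lemma says that a fixed vector, placed at random locations, acts as Gaussian noise.

\begin{lemma}\label{couple}
Let $\alpha\in(0,1)$ and $q<\infty$. Suppose that $z\in\R^n$ satisfies
\[
\frac1n\sum_iz_i^2\one\{|z_i|>q\}\le\alpha^2,\qquad\bigl||z|/\sqrt n-t\bigr|\le\alpha.
\]
For $n\ge n_0(\alpha,q)$, we can couple $X$ and $\zeta$ so that $\E\|Z_z-Z'\|_*^2\le C\alpha^2N$.
\end{lemma}

\begin{proof}
Form $z'$ by setting the entries with $|z_i|>q$ to zero and rounding the others to multiples of $\alpha$. Lemma~\ref{nets}(iv) gives $\E\|Z_z-Z_{z'}\|_*^2\le C\alpha^2N$. The measure $Z_{z'}$ is a linear combination of a bounded number of independent centered empirical measures, one for each value of $z'$.

Consider one of them, with $m\le n$ points. By adding or deleting points, couple it with a compensated Poisson process of rate $m$. The difference is a centered empirical measure of $O(\sqrt n)$ points on average, plus a multiple of Lebesgue measure whose coefficient has second moment $m$. Its squared seminorm has mean $O(N/\sqrt n+1)$.

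Next, independently on each $I\in\Ps$, couple the Poisson process with $\sqrt m$ times a Brownian motion. By Donsker's theorem and uniform integrability, the mean squared maximal difference on $I$ can be made $o(n|I|)$ as $n|I|\to\infty$, uniformly in $m\le n$. It is always $O(n|I|)$. By Lemma~\ref{part}, the total contribution to the squared seminorm is $o(N)$.

Summing over the values of $z'$ yields a Brownian motion $\mathbb B$ with $\E\|Z_{z'}-|z'|\mathbb B\|_*^2=o(N)$. Replacing $|z'|$ by $t\sqrt n$ costs $C\alpha^2N$. Let $\zeta_k/\sqrt n$ be the increment of $\mathbb B$ over $((k-1)/n,k/n]$. On any interval, $Z'$ and $t\sqrt n\,\mathbb B$ differ by at most $\Gamma$ plus the contributions of two incomplete cells. Hence
\[
\E\|Z'-t\sqrt n\,\mathbb B\|_*^2\le C\sum_{I\in\Ps}\frac{\log(2+n|I|)}{n|I|}=o(N).\qedhere
\]
\end{proof}

\section{The effect of one covariate}\label{sec:add}

Write $X_j=(X_{1j},\dots,X_{nj})$, $T_j=\F-f_j$ and $N_j=N(f_j)$. For $S\subseteq\{1,\dots,p\}$, define
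\[
\C_S=\R\one+\sum_{j\in S}\{u(X_j):u\in T_j\},\qquad H_S(y)=\tfrac12\dist(y,\C_S)^2,\qquad r_S=\nabla H_S(\eps).
\]
The set $\C_S$ is a polyhedron containing the origin. The function $H_S$ is convex, has a $1$-Lipschitz gradient and is invariant under adding multiples of $\one$. The vector $r_S$ is the residual when the components in $S$ are fitted and the others are known, so $r_{\{1,\dots,p\}}=\hat r$.

Let $\E_\eps$ denote expectation given the covariates, and put
\[
\beta_S^2=\frac{\E_\eps|r_S|^2}n,\qquad a_S=\frac{\E_\eps\ip\eps{r_S}}{n\sigma^2},\qquad\tau_S=\frac{\beta_S}{a_S}.
\]
Since $|r_S|^2\le\ip\eps{r_S}\le|\eps||r_S|$, we have $\beta_S^2/\sigma^2\le a_S\le\beta_S/\sigma\le1$. Fix $\eta\in(0,\sigma/2)$, on which constants may now depend, and let $G_S$ be the event $\{\beta_S\ge\eta\}$. On $G_S$ we have $a_S\ge c$ and $\sigma\le\tau_S\le\sigma^2/\eta$. The events $G_S$ shrink as $S$ grows.

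If $j\notin S$, then the error $\hat u_j$ of the $j$th component in any fit of the model $S\cup\{j\}$ minimizes $H_S(\eps-u(X_j))$ over $T_j$. We shall show that this criterion is nearly a quadratic in $u$ with curvature $a_S$.

\subsection{Curvature in a random direction}

Let $H:\R^n\to\R$ be any convex function with a $1$-Lipschitz gradient. For a set $A$ of $m$ coordinates, put
\[
B(w)=H(\eps-w)-H(\eps)+\ip{\nabla H(\eps)}w,\qquad a(H,A)=\frac1{m\sigma^2}\sum_{i\in A}\E\,\eps_i\partial_iH(\eps).
\]
By Stein's lemma, $a(H,A)$ is the average over $A$ of the numbers $\E\partial_i^2H(\eps)\in[0,1]$. The function $B$ is convex and nonnegative, and $|\nabla B|^2\le2B$. Thus $\sqrt{2B}$ is $1$-Lipschitz and has convex sublevel sets.

\begin{lemma}\label{curv}
Let $w_i$, $i\in A$, be i.i.d.\ with mean zero, bounded by $\delta<\sigma^2$ and independent of $\eps$. Let $w_i=0$ for $i\notin A$, and put $\nu^2=\E|w|^2$. For $1\le M\le\delta^2m$,
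\[
\P\Bigl(\bigl|B(w)-\tfrac12a(H,A)\nu^2\bigr|>C\sqrt\delta\,(\nu^2+M)\Bigr)\le Ce^{-M}.
\]
\end{lemma}

\begin{proof}
We smooth $H$ with a small part of the noise. Put $s=\sqrt\delta$ and write $\eps=\eps'+sg$, with $\eps'$ and $g$ independent and normal, and $g$ standard. Let $H^s(y)=\E H(y+sg)$. The expectation $B^s(w)$ of $B(w)$ over $g$ is the analogue of $B$ for $H^s$ at $\eps'$.

Each of the following three bounds fails with probability at most $Ce^{-M}$:
\[
|B(w)-B^s(w)|\le Cs|w|\sqrt M,\qquad|w|\le\nu+C\delta\sqrt M,\qquad
\Bigl|\sqrt{B^s(w)}-\sqrt{\E_wB^s(w)}\Bigr|\le C\delta\sqrt M.
\]
The first holds because $B(w)$ is $2s|w|$-Lipschitz in $g$. The other two follow from Talagrand's inequality \cite{Tal}: a $1$-Lipschitz function with convex sublevel sets, of independent variables bounded by $\delta$, is sub-Gaussian about its median with constant $C\delta$. As $\E_wB^s\le\nu^2/2$, the three bounds give $|B(w)-\E_wB^s(w)|\le C\sqrt\delta(\nu^2+M)$.

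Since $0\le\partial_i^2H\le1$, we have $|\partial_i^3H^s|\le1/s$. Put $\Delta_A=\sum_{i\in A}\partial_i^2$. Expanding $\partial_iH^s$ in the $i$th coordinate and using independence, we obtain
\[
\E_wB^s(w)=-\int_0^1\E_w\ip w{\nabla H^s(\eps'-xw)}\,dx
=\frac{\nu^2}m\int_0^1x\,\E_w\Delta_AH^s(\eps'-xw)\,dx+O(\delta\nu^2/s).
\]
The function $\Delta_AH^s(y)=s^{-1}\sum_{i\in A}\E g_i\partial_iH(y+sg)$ is $(\sqrt m/s)$-Lipschitz, and its mean at $\eps'$ is $m\,a(H,A)$. Outside an event of probability $Ce^{-M}$, it follows that for all $x\in[0,1]$,
\[
\bigl|m^{-1}\E_w\Delta_AH^s(\eps'-xw)-a(H,A)\bigr|\le\frac{C(\nu+\sqrt M)}{s\sqrt m}\le C\sqrt\delta.\qedhere
\]
\end{proof}

We now make this uniform over the class $T$ of Section~\ref{sec:uni}, with $X$ independent of $\eps$. On $E$ the functions need not be small, and there we only bound the curvature from below.

\begin{lemma}\label{unif}
Suppose that $H$ is invariant under adding multiples of $\one$, and that $a:=a(H,\{1,\dots,n\})\ge c$.

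\textup{(i)} There is a random variable $\Upsilon$ with $\E\Upsilon^2\le CN^2$ such that, for all $u\in T$,
\[
B(u(X))\ge c\|u\|^2-\Upsilon,\qquad|u(X)|^2\le C\|u\|^2+\Upsilon.
\]

\textup{(ii)} Fix $\lambda\ge1$ and $s>0$, and write $u_E=u\one_E$. Uniformly over $u\in T$ with $\|u\|\le\lambda\sqrt N$,
\begin{gather}
B(su(X))=B(su_E(X))+\tfrac12as^2\|u\one_{E^c}\|^2+o_P(N),\label{dec}\\
c\|u_E\|^2-o_P(N)\le B(u_E(X))\le\tfrac12|u_E(X)|^2\le C\|u_E\|^2+o_P(N).\label{onE}
\end{gather}
\end{lemma}

\begin{proof}
Let $\sup|v|\le2\Gamma$ and $v^\circ=v-\int v$. For $0<x\le1$, invariance and convexity give $B(v(X))\ge B(xv^\circ(X))$. Take $x$ to be a small constant, and apply Lemma~\ref{curv} with $\delta=4\Gamma x$ and $M=\nu^2$. We obtain
\begin{equation}\label{single}
\P\bigl(B(v(X))<c\|v^\circ\|^2\bigr)\le C\exp(-c\|v^\circ\|^2).
\end{equation}

For (i), use the nets of Lemma~\ref{nets}(ii) with a small constant $\alpha$ and the radii $\rho=2^k\sqrt N$. Outside an event of probability $C\exp(CN-c\rho^2)$, the lower bound in \eqref{single} holds for every net element of norm at least $\rho/4$. Lemma~\ref{nets}(i) and the Lipschitz property of $\sqrt{2B}$ then give $B(u(X))\ge c\|u\|^2-\Xi_K$ whenever $\rho/2<\|u\|\le\rho$. Let $\rho_*$ be the largest radius at which the exceptional event occurs, or $\sqrt N$ if there is none. Then $\Upsilon=C(\rho_*^2+\Xi_K)$ has the required moment bound and gives the first inequality. The second follows from Lemma~\ref{nets}(i) and (ii).

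For (ii), take $\rho=\lambda\sqrt N$. It is enough to prove the claims on the $\alpha\rho$-nets and then let $\alpha\to0$. The net for the functions $u_E$ has $e^{o(N)}$ elements, and $\|u_E^\circ\|\sim\|u_E\|$ because $|E|\to0$. Applying \eqref{single} to the elements with $\|u_E\|^2\ge\alpha N$ gives the first inequality in \eqref{onE}. The last one follows from Lemma~\ref{nets}(i) and (ii).

For \eqref{dec}, let $u$ belong to the net for $T$, which has $e^{O(N)}$ elements. Condition on $A=\{i:X_i\notin E\}$ and on the $X_i$ with $i\notin A$. With probability tending to one, $A$ has $n(1-o(1))$ elements. The average $c_u$ of $u$ over $E^c$ satisfies $nc_u^2\le C|E|\|u\|^2=o(N)$. We may therefore replace $su(X)$ by $w'+w$, where
\[
w'=su_E(X),\qquad w=s\bigl((u-c_u)\one_{E^c}\bigr)(X).
\]
Now $B(w'+w)=B(w')+\ip{\nabla B(w')}w+B'(w)$, where $B'$ is formed from $H'=H(\cdot-w')$. We have $|w'|=O_P(\sqrt N)$ uniformly in $u$, and hence $a(H',A)=a+o_P(1)$.

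By \eqref{small}, the entries of $w$ are bounded by some $\delta$ of order $N^{-1/4}$. Take $M$ to be a large multiple of $N$, so that a union bound over the net is possible. Hoeffding's inequality, given $\eps$, bounds the middle term by $C\delta|w'|\sqrt M=o_P(N)$. Lemma~\ref{curv} gives $B'(w)=\frac12as^2\|u\one_{E^c}\|^2+o_P(N)$.
\end{proof}

\subsection{Adding a component}

In this subsection we consider only sets $S$ with $\sum_{j\in S}N_j\le Cn$. For $j\notin S$, apply Lemma~\ref{unif} to $H_S$, conditionally on the covariates in $S$. Comparing $\hat u_j$ with zero gives $B(\hat u_j(X_j))\le\ip{r_S}{\hat u_j(X_j)}$. Together with Lemma~\ref{nets}(iii), this shows that on $G_S$,
\begin{equation}\label{apriori}
\|\hat u_j\|^2+|\hat u_j(X_j)|^2+|\ip{r_S}{\hat u_j(X_j)}|\le C\bigl(N_j+\Upsilon+\|Z_{r_S}\|_*^2\bigr)=:\Omega_j.
\end{equation}
Since $r_S$ is independent of $X_j$ and $|r_S|\le|\eps|$, we have $\E\Omega_j\one_{G_S}\le CN_j$. To use Lemma~\ref{couple}, we need to know that $|r_S|^2$ is not carried by a few observations.

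\begin{lemma}\label{ui}
For each $\lambda>0$ there is a random vector $r^\lambda$, depending only on $\eps$ and the covariates in $S$, such that
\[
\E\sum_i(r_i^\lambda)^4\le C_\lambda n,\qquad\E|r_S-r^\lambda|^2\one_{G_S}\le C\lambda n.
\]
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the minimum of
\[
\Bigl|\eps-m\one-\sum_{j\in S}u_j(X_j)\Bigr|^2+\lambda\sum_{j\in S}\|u_j\|^2\qquad\text{over }m\in\R,\ u_j\in T_j.
\]
It is attained, by Helly's selection theorem. Let $m,u_j$ be minimizers and $r^\lambda$ the residual vector. If $\hat u_j$, $j\in S$, are the errors of the unpenalized fit, then
\[
|r^\lambda-r_S|^2\le|r^\lambda|^2-|r_S|^2\le\lambda\sum_{j\in S}\|\hat u_j\|^2.
\]
The second claim follows by applying \eqref{apriori} to each set $S\setminus\{j\}$.

For the first, replace observation $i$ by an independent copy $(X',\eps')$, and let $\mathcal V'$ be the new minimum. Put $\xi=\eps'-m-\sum_ju_j(X_j')$. Inserting the old minimizers gives $\mathcal V'\le\mathcal V-(r_i^\lambda)^2+\xi^2$. Thus
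\[
(r_i^\lambda)^2\le(\mathcal V-\mathcal V')_++\xi^2\qquad\text{and}\qquad(\mathcal V'-\mathcal V)_+\le\xi^2.
\]
The difference $\mathcal V-\mathcal V'$ is symmetrically distributed, so $\E(r_i^\lambda)^4\le4\E\xi^4$.

Given the original data, the $u_j(X_j')$ are independent, centered and bounded, and their total variance is at most $v:=|\eps|^2/(\lambda n)$. The fourth moment of their sum is therefore at most $C(v^2+v)$. Moreover $r^\lambda\perp\one$, so Lemma~\ref{nets}(iii) gives
\[
|m|\le\frac{|\eps|}{\sqrt n}+C(v+1)^{1/2}\Bigl(\frac1n\sum_{j\in S}\|Z_\one\|_{*,j}^2\Bigr)^{1/2},
\]
where the $j$th seminorm is formed from $f_j$ and $X_j$. By Lemma~\ref{nets}(iv), $\E m^4\le C_\lambda$. Hence $\E\xi^4\le C_\lambda$.
\end{proof}

\begin{proposition}\label{one}
Let $j\notin S$ and $S'=S\cup\{j\}$. After multiplication by $\one_{G_S}$, each of the following is $o(N_j)$ in $L^1$, uniformly in $S$ and $j$:
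\begin{gather}
\|\hat u_j\|^2-R_j(\tau_S),\label{e1}\\
\tfrac12|r_S|^2-\tfrac12|r_{S'}|^2-\beta_S\varphi_j(\tau_S),\label{e2}\\
\ip{r_{S'}}{\hat u_j(X_j)}-\beta_S\psi_j(\tau_S).\label{e3}
\end{gather}
Also, on $G_S$ we have $\sup_J|\int_J\hat u_j|=o_P(n^{-1/3})$, the supremum being over intervals.
\end{proposition}

\begin{proof}
We work on $G_S$ and drop the index $j$. Put $a=a_S$, $t=\tau_S$ and $z=r_S/a$. Gaussian concentration gives $|z|/\sqrt n=t+o_P(1)$. By Lemma~\ref{ui}, for every $\alpha>0$ the hypotheses of Lemma~\ref{couple} hold with probability close to one when $q$ is large. Applying that lemma conditionally on $\eps$ and the covariates in $S$, we may assume that $\|Z_z-Z'\|_*^2=o_P(N)$.

The function $\hat u$ minimizes
\[
F(u):=H_S(\eps-u(X))-H_S(\eps)=B(u(X))-a\int u\,dZ_z
\]
over $T$. Both $\|\hat u\|$ and $\|\tilde U\|$ are $O_P(\sqrt N)$. For either of these functions, \eqref{dec} and Lemma~\ref{nets}(iii) give
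\[
F(u)=aQ(u)+B(u_E(X))-\tfrac12a\|u_E\|^2+o_P(N).
\]
By \eqref{onE} and Lemma~\ref{oracle}, it follows that $F(\tilde U)=aQ(U)+o_P(N)$, whereas for some $c\le a/2$,
\[
F(\hat u)\ge aQ(U)+\tfrac12a\|\hat u-U\|^2-(\tfrac12a-c)\|\hat u_E\|^2-o_P(N).
\]
Now $\|\hat u_E\|^2\le\|\hat u-U\|^2+o_P(N)$ and $F(\hat u)\le F(\tilde U)$. We conclude that
\[
\|\hat u-U\|^2=o_P(N),\qquad F(\hat u)=aQ(U)+o_P(N)=-\beta_S\varphi(t)+o_P(N).
\]
This proves \eqref{e1} and \eqref{e2} in probability. It also proves the last claim, by Lemma~\ref{oracle}(iii) and $N\le Cn^{1/3}$.

Since $|\hat u_E(X)|^2=o_P(N)$, equation \eqref{dec} gives $B(s\hat u(X))=\frac12as^2R+o_P(N)$ for each $s>0$. The left side is convex in $s$, so its derivative at $s=1$ is $aR+o_P(N)$. As $r_{S'}=r_S-\nabla B(\hat u(X))$, we obtain
\[
\ip{r_{S'}}{\hat u(X)}=B(\hat u(X))-F(\hat u)-aR+o_P(N)=\beta_S\psi(t)+o_P(N).
\]

Finally, all three quantities are bounded by $C\Omega_j$. By Lemmas~\ref{ui} and \ref{nets}(iv), the variable $\Omega_j\one_{G_S}/N_j$ is at most the sum of a term with second moment at most $C_\lambda$ and a term with mean at most $C\lambda$. It is therefore uniformly integrable, and the convergence holds in $L^1$.
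\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We add the components one at a time and show that $(\beta_S,\tau_S)$ follows the deterministic sequence $(b_k,t_k)$ of Section~\ref{sec:main}. The $b_k$ decrease from $b_0=\sigma$. Let $k_*$ be the last index with $b_{k_*}\ge2\eta$. From $\Psi_{k_*}(\sigma)>0$ and $\varphi_j(\sigma)\ge R_j(\sigma)/(2\sigma)\ge cN_j$, we get $\sum_{j\le k_*}N_j\le Cn$. Proposition~\ref{one} therefore applies to subsets of $\{1,\dots,k_*\}$.

\emph{The deterministic recursion.} By \eqref{leg},
\[
b_k=\Theta_k(t_k),\qquad\text{where }\Theta_k(t):=\frac{\sigma^2}t-\frac1n\sum_{j\le k}\psi_j(t).
\]
Since the $\psi_j$ are nondecreasing,
\begin{equation}\label{inv}
|t-t'|\le C|\Theta_k(t)-\Theta_k(t')|\qquad\text{for }t,t'\in[\sigma,\sigma^2/\eta].
\end{equation}
For $k\le k_*$, the difference $b_{k-1}-b_k$ lies between $\varphi_k(t_{k-1})/n$ and $\varphi_k(t_k)/n$. So \eqref{inv} gives $|t_k-t_{k-1}|\le CN_k/n$, and hence
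\begin{equation}\label{det}
b_k=b_{k-1}-\varphi_k(t_{k-1})/n+O(N_k^2/n^2).
\end{equation}

\emph{The random recursion.} Use the subscript $k$ for $S=\{1,\dots,k\}$, and define $e_k,e_k'$ by
\begin{equation}\label{ran}
\beta_k=\Theta_k(\tau_k)+e_k,\qquad\beta_k=\beta_{k-1}-\varphi_k(\tau_{k-1})/n+e_k'.
\end{equation}
Applying $\E_\eps$ to \eqref{e2} shows that $\beta_{k-1}^2-\beta_k^2=2\beta_{k-1}\varphi_k(\tau_{k-1})/n+o(N_k/n)$ in $L^1$ on $G_{k-1}$. Since $\eta\le\beta_{k-1}\le\sigma$ there and $N_k/n\to0$, it follows that $\E|e_k'|\one_{G_{k-1}}=o(N_k/n)$.

Next, $r_S\perp\one$ implies
\[
\ip{r_S}{\eps-r_S}=\sum_{j\in S}\ip{r_S}{\hat u_j(X_j)}.
\]
Apply $\E_\eps$, and use \eqref{e3} for each set $S\setminus\{j\}$. Because $|r_S-r_{S\setminus\{j\}}|\le|\hat u_j(X_j)|$, removing $j$ changes $\beta_S$ and $\tau_S$ by $O(n^{-1/3})$ in $L^1$ on $G_S$. Hence
\[
a_S\sigma^2-\beta_S^2=\frac{\beta_S}n\sum_{j\in S}\psi_j(\tau_S)+o(1)
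\]
in $L^1$ on $G_S$. Dividing by $\beta_S$ gives $\E|e_k|\one_{G_k}=o(1)$, uniformly in $k\le k_*$.

\emph{Comparison.} Put $d_k=|\beta_k-b_k|$, so that $d_0=O(1/n)$. On $G_k$, inequality \eqref{inv} gives $|\tau_k-t_k|\le C(d_k+|e_k|)$. Subtracting \eqref{det} from \eqref{ran}, we find that on $G_{k-1}$,
\[
d_k\le\Bigl(1+\frac{CN_k}n\Bigr)d_{k-1}+\frac{CN_k}n|e_{k-1}|+|e_k'|+\frac{CN_k^2}{n^2}.
\]
The events $G_k$ decrease and $\sum_{k\le k_*}N_k\le Cn$. Iteration therefore gives $\max_{k\le k_*}d_k\one_{G_{k-1}}\to0$ in $L^1$. At the first index $k\le k_*$ for which $G_k$ failed, we would have $d_k\ge\eta$. Consequently,
\begin{equation}\label{track}
\P(G_{k_*})\to1,\qquad\beta_{k_*}-b_{k_*}=o_P(1),\qquad\tau_{k_*}-t_{k_*}=o_P(1).
\end{equation}

\emph{Conclusion.} Suppose that $k_*<p$. On $[\sigma,\sigma^2/\eta]$ we have $\Psi_{k_*+1}\ge b_{k_*}-o(1)>\eta$. By \eqref{leg}, the minimum of $\Psi_{k_*+1}$ is then attained in this interval, and so $b_{k_*}\le2\eta+o(1)$. Hence $\beta_p\le\beta_{k_*}\le2\eta+o_P(1)$, while $b\le2\eta$. Whether or not $k_*<p$, we thus have $|\beta_p-b|\le2\eta+o_P(1)$. Since $\eta$ is arbitrary and $|\hat r|$ is $1$-Lipschitz in $\eps$, the first assertion follows.

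If $\limsup\gamma<1$, then $b\ge\sigma(1-\gamma)$, and we can choose $\eta$ so that $k_*=p$ for large $n$. Then $\tau=t_p$ is bounded. Both parts of \eqref{m1} follow from \eqref{e1} with $S=\{1,\dots,p\}\setminus\{j\}$, together with \eqref{track}, \eqref{fp} and $R_j\ge cN_j$.

Finally, the second order Stein identity \cite{BZ} gives
\[
\E\bigl(\sigma^2(n-\widehat{\mathrm{df}})-\ip\eps{\hat r}\bigr)^2\le2\sigma^4n,
\]
and by Poincar\'e's inequality $\ip\eps{\hat r}$ has conditional variance $O(n)$ given the covariates. So $1-\widehat{\mathrm{df}}/n=a_p+o_P(1)=b/\tau+o_P(1)$, which proves \eqref{m2}.\qed

\section{The limit distribution of the additive LSE}\label{sec:point}

Earlier work on additive isotonic regression falls into two groups. The first keeps $p$ fixed. The model goes back to Bacchetti \cite{Bac}, and Chen and Samworth \cite{CS} proved consistency for general shape restricted additive models. Mammen and Yu \cite{MY} formulated the oracle property, allowing dependent covariates. Lattice designs are treated by Guntuboyina and Sen \cite{GS} and by Ren \cite{Ren}. The second group lets $p$ grow and relies on sparsity and penalization. It includes the method of Fang and Meinshausen \cite{FM}, the rates of Tan and Zhang \cite{TZ} for penalized additive models, and the two-step estimator of Gregory, Mammen and Wahl \cite{GMW} for smooth components. The following result concerns the LSE itself, over the whole range below the transition.

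\begin{theorem}\label{point}
Suppose that $\limsup\gamma<1$. Let $f_1$ be a fixed function that has a continuous positive derivative near $x_0\in(0,1)$. Then \eqref{chern} holds.
\end{theorem}

\begin{remark}[Confidence intervals]
By \eqref{m2}, we may replace $\tau$ in \eqref{chern} by $\hat\tau$. By \eqref{m1} and monotonicity, a difference quotient of $\hat f_1$ with step $1/\log n$ is consistent for $f_1'(x_0)$. This gives asymptotically exact intervals without knowledge of $\sigma$. Intervals based on the true $\sigma$ are too short by the factor $(\sigma/\tau)^{2/3}$.
\end{remark}

Theorem~\ref{main} controls an average over about $n^{1/3}$ windows of length $n^{-1/3}$, and says nothing about a given one. To reach $x_0$, we apply Lemma~\ref{curv} within a sequence of shrinking windows.

Write $f=f_1$, $\hat f=\hat f_1$ and $X_i=X_{i1}$. Put $S=\{2,\dots,p\}$, $r=r_S$, $a=a_S$ and $z=r/a$. The vector $z$ is independent of the $X_i$ and has sum zero. By Section~\ref{sec:add}, $a\ge c$ with probability tending to one, and $|z|/\sqrt n=\tau+o_P(1)$. Choose $h_0$ so that $f'$ is continuous and positive on $[x_0-3h_0,x_0+3h_0]\subseteq(0,1)$. We consider windows
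\[
W=[x_0-h,x_0+h],\qquad h\le h_0,\qquad L:=hn^{1/3}\ge n^{0.01},
\]
and write $|u|_W^2=\sum_{X_i\in W}u(X_i)^2$. We may assume that every interval of length $\ell\ge n^{-1/3}$ contains between $n\ell/2$ and $2n\ell$ of the $X_i$.

Let $\tilde f$ be the ordinary isotonic regression of $f(X_i)+z_i$ on $X_i$, and let $\tilde f_W$ be the same fit using only the points in $W$. When sorted by $X_i$, the errors $z_i$ are exchangeable, and an average of $m$ of them has conditional variance at most $|z|^2/(nm)$. The martingale proof of \eqref{ptw} needs only these two facts. It gives
\begin{equation}\label{tilde}
|\tilde f-f|_{2W}^2+|\tilde f_W-f|_W^2=O_P(L),\qquad\tilde f(x_n)-f(x_n)=O_P(n^{-1/3})
\end{equation}
for any deterministic $x_n\in2W$. Hence, with probability tending to one, $\tilde f$ jumps in both components of $W\setminus\frac12W$. By the min--max formula, $\tilde f_W$ and $\tilde f$ then agree at the sample points of $\frac12W$.

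\begin{lemma}\label{local}
With probability tending to one,
\[
|\hat f-f|_{2W}^2\le L\log n\qquad\text{implies}\qquad\min_{x\in\R}|\hat f-\tilde f-x|_{W/2}^2\le Ln^{-0.04}.
\]
\end{lemma}

\begin{proof}
All statements below hold with probability tending to one, under the stated hypothesis. Put $A=\{i:X_i\in W\}$. Its size $m$ is of order $Ln^{2/3}$. If $g$ is nondecreasing and $|g-f|_{2W}^2\le CL\log n$, then the Lipschitz property of $f$ gives
\begin{equation}\label{sup}
\sup_W|g-f|\le C(L\log n/n)^{1/3}=o\bigl(\min(h,n^{-1/5})\bigr).
\end{equation}

\emph{Step 1: two candidates.} Round $\hat f(x_0-h)$ up and $\hat f(x_0+h)$ down to multiples $\ell_-<\ell_+$ of $n^{-2}$. Form $g_1$ by truncating $\hat f$ to $[\ell_-,\ell_+]$ on $W$ and shifting the two outer parts of $\hat f$ by the rounding errors. Then $g_1$ is nondecreasing, $V(g_1)\le\Gamma$ and $\sup|g_1-\hat f|\le n^{-2}$.

Let $g_2$ equal $g_1$ off $W$. On $W$, let it be $\tilde f_W+x$ truncated to $[\ell_-,\ell_+]$, with $x$ chosen so that $g_1$ and $g_2$ have the same sum over $A$. Consider the convex set of vectors on $A$ that are nondecreasing in $X_i$, take values in $[\ell_-,\ell_+]$ and have this sum. It contains $g_1$, and $g_2$ is the projection on it of both $f+z$ and $\tilde f_W$. Therefore
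\begin{equation}\label{proj}
|g_1-g_2|_W^2\le|g_1-f-z|_W^2-|g_2-f-z|_W^2,
\end{equation}
and $|g_1-g_2|_W\le|g_1-\tilde f_W|_W$. By \eqref{tilde}, both candidates satisfy \eqref{sup}. In particular $g_2$ is not truncated on $\frac12W$, so $g_2=\tilde f+x$ at the sample points there. It suffices to bound the right side of \eqref{proj}.

\emph{Step 2: minimizing over everything outside the window.} Let $\C$ be the sum of $\C_S$ and the set of vectors $((g-f)\one_{W^c})(X)$, where $g$ is nondecreasing, $V(g)\le\Gamma$ and $g(x_0\pm h)=\ell_\pm$. Write
\[
((g_k-f)\one_W)(X)=\hat y\one_A+w_k,\qquad k=1,2,
\]
where $w_k$ is supported on $A$ and has sum zero. Round $\hat y$ to a multiple $y$ of $n^{-2}$, and define
\[
H(\cdot)=\tfrac12\dist(\cdot-y\one_A,\C)^2.
\]
Both sets $\C+\hat y\one_A+w_k$ are contained in $\C_{\{1,\dots,p\}}$, and the first comes within $n^{-3/2}$ of the least squares fit. It follows that
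\begin{equation}\label{opt}
H(\eps-w_1)\le H(\eps-w_2)+O(1/n),\qquad|\nabla H(\eps-w_1)-\hat r|=o(1).
\end{equation}
By \eqref{apriori}, $|\hat r-r|=O_P(n^{1/6})$. Hence $d:=\nabla H(\eps)-r$ satisfies $|d|\le n^{1/6}\log n$.

Condition on $A$, on the $X_i$ with $i\notin A$, and on the other covariates. The $X_i$ with $i\in A$ are then i.i.d.\ uniform on $W$, and $H$ is one of $O(n^6)$ fixed functions, indexed by $(\ell_-,\ell_+,y)$. For each of these, $|d|$ is $2$-Lipschitz in $\eps$. By Gaussian concentration and a union bound, we may restrict attention to those with $\E_\eps|d|^2\le n^{2/5}$. For them,
\[
a(H,A)=a(H_S,A)+O(n^{1/5}m^{-1/2})=a+O_P(n^{-2/15}),
\]
because $A$ is a uniformly random set of its size, independent of $H_S$.

\emph{Step 3: the linear term.} Let $d^\circ$ be the restriction of $d$ to $A$, minus its average. For each fixed $H$, this vector does not depend on the $X_i$ with $i\in A$. Symmetrization and the bounded differences inequality give
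\[
\sup_J\Bigl|\sum_{i\in A}d_i^\circ\one\{X_i\in J\}\Bigr|\le C|d|\sqrt{\log n},
\]
simultaneously for all $H$. The monotone functions $g_k$ and $f$ vary by $O(h)$ on $W$. Hence
\[
|\ip d{w_k}|\le Ch\,n^{1/5}\sqrt{\log n}=CLn^{-2/15}\sqrt{\log n}.
\]

\emph{Step 4: the quadratic term.} Put $\alpha=n^{-1/20}$ and $\delta=n^{-1/5}$. Monotone functions with range of length $\rho$ can be covered by $\exp(C\rho/\rho')$ brackets of $L^2$ size $\rho'$, for any probability measure \cite[Theorem 2.7.5]{VW}. The functions $g-f$ on $W$ that satisfy \eqref{sup} can therefore be covered by $\exp(CL/\alpha)$ brackets whose widths $v$ satisfy $v\le\delta$ and $n\int_Wv^2\le\alpha^2L$. Choose one such function in each bracket and subtract its average over $W$. Let $w$ be the resulting vector of values on $A$.

Take $M=C'L/\alpha$ with $C'$ large, and note that $\log n\ll M\le\delta^2m$. Bernstein's inequality gives $|v|_W^2\le C\alpha^2L$ for all brackets. Hoeffding's inequality shows that centering $w$ at its empirical mean moves it by at most $C\delta\sqrt M\le\alpha\sqrt L$. So each $w_k$ is within $C\alpha\sqrt L$ of one of the vectors $w$.

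Apply Lemma~\ref{curv} to all these vectors, for every $H$ and also for the function $\frac12|\cdot|^2$. Since $|w_k|^2\le CL\log n$ and $\sqrt{2B}$ is $1$-Lipschitz, we obtain
\[
B(w_k)=\tfrac12a|w_k|^2+O(Ln^{-1/20}\log n).
\]
Together with Step 3, this gives
\[
H(\eps-w_k)-H(\eps)=a\bigl(\tfrac12|w_k|^2-\ip z{w_k}\bigr)+O(Ln^{-1/20}\log n).
\]
The two candidates have the same sum over $A$. By \eqref{opt}, the right side of \eqref{proj} is therefore $O(Ln^{-1/20}\log n)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{point}]
Let $W_k$ be the window with $h=h_0n^{-0.02k}$, let $L_k$ be its value of $L$, and stop at the last $k$ with $L_k\ge n^{0.01}$. The number of windows is bounded. We prove by induction that there are random $y_k=o_P(n^{-1/3})$ such that, with probability tending to one,
\begin{equation}\label{ind}
|\hat f-\tilde f-y_k|_{W_k/2}^2\le L_kn^{-0.04}.
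\end{equation}
For $k=0$, the hypothesis of Lemma~\ref{local} holds by \eqref{apriori}. The sample average of $\tilde f-f$ over $\frac12W_0$ is $O_P(n^{-1/2})$, by Marshall's inequality. That of $\hat f-f$ is $o_P(n^{-1/3})$, by the last claim of Proposition~\ref{one} and the Dvoretzky--Kiefer--Wolfowitz inequality. Hence $y_0=o_P(n^{-1/3})$.

If \eqref{ind} holds for $k$, then \eqref{tilde} gives $|\hat f-f|_{2W_{k+1}}^2=O_P(L_{k+1})$, and Lemma~\ref{local} applies to $W_{k+1}$. Comparing the two approximations on $\frac12W_{k+1}$ gives $|y_{k+1}-y_k|\le Cn^{-1/3-0.01}$. This completes the induction.

The last window has $L_k<n^{0.03}$, so the right side of \eqref{ind} tends to zero. Fix $s>0$. Each of the two intervals between $x_0$ and $x_0\pm sn^{-1/3}$ contains of order $n^{2/3}$ sample points, and hence one at which $\hat f-\tilde f=o_P(n^{-1/3})$. By monotonicity,
\begin{equation}\label{sand}
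\tilde f(x_0-sn^{-1/3})-o_P(n^{-1/3})\le\hat f(x_0)\le\tilde f(x_0+sn^{-1/3})+o_P(n^{-1/3}).
\end{equation}

The classical limit theorem for isotonic regression \cite{Brunk,Wright} uses two properties of the errors: a maximal inequality for long averages, and convergence of the local partial sum process to Brownian motion. For the errors $z_i$, the first is Doob's inequality, already used in \eqref{tilde}. The second says that $x\mapsto n^{-1/3}\tau^{-1}Z_z((x_0,x_0+xn^{-1/3}])$, together with its counterpart to the left of $x_0$, converges to a two-sided Brownian motion. This follows from Lemma~\ref{ui} by the truncation, rounding and Poisson approximation in the proof of Lemma~\ref{couple}. Thus \eqref{chern} holds for $\tilde f-f$ at the points $x_0\pm sn^{-1/3}$. Since $\mathbb Z$ has a continuous distribution, letting $s\to0$ in \eqref{sand} completes the proof.
\end{proof}

\end{document}
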